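# 3-connected Reduction for Edge Reconstruction of Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The *edge deck* of a graph is the multiset of its subgraphs obtained by deleting one edge. Harary conjectured in 1964 that it determines every graph with at least four edges. We prove this for all planar graphs with sufficiently many edges, with no assumption on degrees or connectivity.

The proof builds on the 3-connected reduction of Fiala, Klavík, Kratochvíl and Nedela, which treats 1-cuts and 2-cuts together and records the symmetries of the pieces it removes. We show that two non-isomorphic planar graphs with the same deck can differ only by reversing a small piece at a 2-cut. We then exclude such reversals using the symmetries of polyhedra.

## 1 Introduction

Reconstruction problems ask whether a structure is determined by its maximal proper substructures. The *edge deck* of a graph $G$ is the multiset of isomorphism types of the graphs $G-e$, where $e\in E(G)$. The graph is *edge-reconstructible* if every graph with the same edge deck is isomorphic to it. Harary [13] conjectured that every graph with at least four edges is edge-reconstructible.

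Counting arguments of Lovász [17], Müller [19] and Nash-Williams [20] prove the conjecture for graphs with $n$ vertices and more than about $n\log_2 n$ edges. The remaining graphs are sparse, and planar graphs have been a test case since the 1970s.

### 1.1 Our Results

**Theorem 1.1.** *There is a constant $m_0$ such that every planar graph with at least $m_0$ edges is edge-reconstructible.*

The second graph is not assumed to be planar. We do not estimate $m_0$, so the theorem leaves the planar conjecture open for finitely many graphs, up to isolated vertices.

Suppose that $G$ and $H$ form a counterexample. Edges deleted from $G$ can then be put back in other places to give $G$ or $H$. We call this a *repair*. Section 4 bounds the size of pendant trees and the length of paths and of chains of cycles. The rest of the proof has three steps.

**The descent.** We choose an extremal nested sequence of pieces, each separated by a 1-cut or a 2-cut. Extremality forces every repair to stay in the piece that was damaged (Section 5).

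**Large frames.** The size of each piece is bounded in terms of the size of the next one. Otherwise some 3-connected component or cycle would have more approximate symmetries than planarity allows (Section 6).

**Reversals.** Consequently the sequence contains many pieces of bounded size, and $H$ arises from $G$ by reversing any one of them. The graph between two such pieces has a rotation or a reflection, which no repair can respect (Section 7).

### 1.2 Relation to Earlier Work

**Planar reconstruction.** Edge-reconstructibility is known for planar graphs of minimum degree five [16] and for 4-connected planar graphs [11]. A series of papers by Fan and coauthors treats planar graphs of minimum degree at least three [8], and Zhao studied graphs on surfaces [23]. See Ivanov [15] for a recent result on maximal planar graphs and further references.

With vertices of degree one or two, the results I know concern special classes: trees [4], separable graphs without leaves [3], outerplanar graphs [12] and series-parallel networks [9]. Planarity can be recognized from the vertex deck [2], but vertex reconstruction of planar graphs is listed as open in [6].

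**The reduction.** The decomposition along 2-cuts is classical [21]. From Fiala et al. [10] we take the joint treatment of 1-cuts and 2-cuts, the distinction between symmetric and asymmetric pieces, and the description of automorphisms one piece at a time through spherical groups. They use these ideas to describe regular quotients. Here we apply them to isomorphisms that fail on a few edges.

## 2 Definitions and Preliminaries

### 2.1 Decks and Repairs

Graphs are finite and simple. We write $\mathrm{inj}(F,K)$ for the number of embeddings of $F$ in $K$ as a subgraph, not necessarily induced.

From now on, $G$ and $H$ are non-isomorphic graphs with the same edge deck, and one of them is planar. We assume that their number $m$ of edges is large and derive a contradiction. The word *bounded* and the symbols $O,\Omega$ refer to constants that may depend on earlier constants but not on $G$.

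The following facts are standard [4]. The two graphs have the same degree sequence. After isolated vertices are removed, both are connected, and neither is a tree or a cycle. Kelly's lemma states that

$$\mathrm{inj}(F,G)=\mathrm{inj}(F,H)\quad\text{whenever }F\text{ has fewer than }m\text{ edges}.\tag{1}$$

**Sides.** A *side* $A$ is given by one or two vertices, its *poles*, and a union $U$ of components of the graph without the poles, its *interior*. It consists of the poles, $U$, all edges with an end in $U$, and possibly the edge joining the poles. We put $|A|=|U|$.

Isomorphisms of sides respect the order of the poles. The *reverse* $A^*$ has the opposite order, and $A$ is *symmetric* if $A\cong A^*$. A side is *solid* if it has two poles and contains a cycle through both. It is a *fragment* if $U$ is connected and adjacent to every pole, and the edge joining the poles is not included. A *thread* is a maximal path whose inner vertices have degree two.

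**Repairs.** A *repair* of $X\subseteq E(G)$ is a set $X'$ of $|X|$ pairs of vertices such that $G'=G-X+X'$ is isomorphic to $G$ or $H$. It *restores* a side $A$ if the vertices of $A$ form in $G'$ a side isomorphic to $A$, with the same poles. Part (a) below is the lemma of Nash-Williams [20], and (b) is a weighted form of it.

**Lemma 2.1.** *Let $X=\{e_1,\dots,e_k\}$.*

*(a) There is a repair disjoint from $E(G)$ which gives $G$ if $k$ is even and $H$ if $k$ is odd.*

*(b) Let $e_i\in A_i$, where the $A_i$ are edge-disjoint sides, none meeting the interior of another. Then some repair restores no $A_i$.*

*Proof.* For $K\in\{G,H\}$ and real numbers $\lambda_i$, put
$$\Sigma(K)=\sum_\varphi\prod_{i=1}^k\bigl([\varphi(e_i)\in E(K)]-\lambda_i\bigr),$$
where $\varphi$ runs through the embeddings of $G-X$ in $K$. Each $\varphi$ defines a repair. The sum is a linear combination of the numbers $\mathrm{inj}(G-Y,K)$ with $Y\subseteq X$, and $Y=\emptyset$ has coefficient 1. So (1) gives $\Sigma(G)-\Sigma(H)=\mathrm{inj}(G,G)>0$. Taking all $\lambda_i=1$ proves (a).

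For (b), let $\lambda_i$ be the proportion of embeddings of $A_i-e_i$ in $A_i$ that map $e_i$ to an edge. Group the maps $\varphi$ restoring some $A_i$ by the first such $i$ and by their restriction to the complement of the interior of $A_i$. Within a group only the $i$-th factor varies, and it sums to zero. Hence some $\varphi$ restores no $A_i$. ∎

**Lemma 2.2.** *If neither $G$ nor $H$ has a vertex cover of size $|A|$, then they have equally many fragments isomorphic to $A$.*

*Proof.* We count embeddings of $A$ with no further edge at the image of the interior, by inclusion–exclusion over such edges. Each term is $\mathrm{inj}(F,\cdot)$ for a graph $F$ with a vertex cover of size $|A|$. The term vanishes unless $F$ has fewer than $m$ edges, and then (1) applies. ∎

### 2.2 Skeletons and the Reduction

A *skeleton* is a cycle or a 3-connected planar graph. Its vertices and edges are its *positions*. A 3-connected planar graph has a unique embedding up to reflection [22], and it is the graph of a convex polytope on which all its automorphisms act as isometries [18]. We use three consequences; see also [10, Section 5].

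- **(S1)** The images of three positions determine an automorphism of a skeleton up to a bounded number of choices.
- **(S2)** An edge $\pi$ is reversed by at most two automorphisms, and by only one in a cycle. They are commuting involutions. In the 3-connected case each is a reflection or a half-turn, and there is at most one of each kind. A half-turn fixes at most one position besides $\pi$.
- **(S3)** The vertices strictly on one side of the mirror of a reflection induce a connected subgraph.

An edge of a 3-connected graph is *removable* if deleting it leaves a subdivision of a simple 3-connected graph.

**Theorem 2.3** (Holton, Jackson, Saito and Wormald [14]). *A 3-connected graph with $\nu\ge5$ vertices has at least $(\nu+10)/6$ removable edges. In particular, it has at least three.*

A *configuration* assigns to each position $p$ of a skeleton a side $B_p$, its *branch*, whose poles are the vertex $p$ or the ends of the edge $p$. A side with two poles is *given by a skeleton* if it is such a configuration with a *root edge* $\pi$ joining the poles, where $\pi$ and its ends carry nothing. A *dipole* is a union of branches with two common poles, and a *star* is a union of branches with one common pole.

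The *nodes* of a graph are the cycles and 3-connected graphs in the Tutte decompositions of its blocks [21]. The *reduction tree* of a connected planar graph [10] is a rooted tree invariant under all automorphisms. We call its vertices *parts*. Each part is a star, a dipole, or a configuration on a skeleton, on $K_1$ or on $K_2$. A non-root part is a side, and one with two poles is a dipole or is given by a skeleton.

## 3 Symmetries of Configurations

Let $\gamma$ be an isomorphism between the skeletons of two configurations, possibly the same one. A position $p$ is a *mismatch* of $\gamma$ if $\gamma$ does not extend to an isomorphism from the branch at $p$ to the branch at $\gamma p$.

**Lemma 3.1.** *Fix $d$ and an isomorphism-invariant property of branches. If exactly $f\ge d+3$ branches of the first configuration have this property, then $O(f^3)$ isomorphisms have at most $d$ mismatches.*

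*Proof.* If there is such an isomorphism, at most $f+d$ branches of the second configuration have the property. Among $d+3$ fixed positions with the property, three are mapped to positions with the property. Apply (S1). ∎

Now let $A$ be an asymmetric side which is a dipole or is given by a skeleton. Suppose that branches carry integer *weights*, invariant under isomorphism and reversal. In a dipole we allow empty branches.

A *reduction* at $q$ replaces $B_q$ by a branch whose weight is one less. It is *reversing* if we can then obtain a side isomorphic to $A^*$ by replacing the branch at one position $r$, possibly $r=q$, by a branch whose weight is one more.

For a skeleton, the resulting isomorphism induces an involution $\sigma$ reversing $\pi$. Its mismatches on $A$ form a non-empty $\sigma$-invariant subset of $\{q,r\}$. Comparing weights gives:

$$\text{the mismatches of }\sigma\text{ are }\{q\},\text{ or }\{q,\sigma q\}\text{ with }B_{\sigma q}\text{ one lighter than }B_q.\tag{2}$$

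**Lemma 3.2.** *Suppose that changing the single branch $B_p$ makes $A$ isomorphic to $A^*$. Then $B_p$ is asymmetric, and some symmetry $\tau$ exchanges the poles of $A$, reverses $p$ and has no other mismatch. Moreover, there is no non-empty $\tau$-invariant set of reversing reductions at positions other than $p$.*

*Proof.* Let $A$ be given by a skeleton. The isomorphism induces an involution $\tau$ whose only possible mismatch is $p$. It has a mismatch since $A$ is asymmetric. So $\tau$ reverses $p$, and $B_p$ is asymmetric.

Consider a reversing reduction at $q\ne p$. By (2), $\sigma\neq\tau$. Hence the skeleton is 3-connected, and $\sigma$ is the other involution in (S2).

Suppose that $\sigma p=p$. Then $p$ is not a mismatch of $\sigma$ by (2), so $\sigma$ fixes both ends of $p$, and $\tau$ is the half-turn. The mismatches of $\sigma$ are $\tau$-invariant, so (2) gives $\tau q=q$. But $\tau$ fixes only $\pi$ and $p$.

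Suppose that $\sigma p\ne p$. Then $\tau$ reverses $\sigma p$, so $B_{\sigma p}$ is symmetric. Thus $p$ is a mismatch of $\sigma$, and $q=\sigma p$. The map $\sigma$ sends every reversing reduction of $B_q$ onto $B_p$. Applying this to a reduction and to its image under $\tau$ shows that $B_p$ is symmetric, a contradiction.

For a dipole, write its branches as a formal sum $M$ of isomorphism types, and let $T=B_p$. The difference $M^*-M$ changes sign under reversal, so it equals $T^*-T$. Hence $M-T$ is symmetric, which gives $\tau$. Let $R\to R^-$ be a reversing reduction. Replacing $R$ by $R^*$ if necessary, assume $R\not\cong T$. The second step must then recreate $R$ from $T$, and $R^-\cong T^*$. So $R$ is heavier than $T$, and the same argument applies to $R^*$. It gives $(R^-)^*\cong T^*$, so $T$ is symmetric, a contradiction. ∎

## 4 Pendant Edges, Threads and Chains

The *core* of a graph is its largest subgraph of minimum degree at least two. Edges outside the core are *pendant*.

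**Proposition 4.1.** *The graphs $G$ and $H$ have the same number $W$ of pendant edges, and $W$ is bounded.*

*Proof.* If either graph has a leaf, then (1) shows that they have the same core $C$ and the same $W$. Suppose that $W$ is large. The *weight* of a side is its number of pendant edges, and a branch is *marked* if its weight is positive. Every embedding of a subgraph containing $C$ restricts to an automorphism of $C$. So by (1), moving any prescribed leaf to a suitable place turns either graph into the other.

Take the reduction tree of $C$, and put a star at every vertex. Its branches are all the components hanging there, including the subtrees of the attached tree. Let $P$ be the lowest part containing all pendant edges of $G$. By symmetry, assume that the corresponding part for $H$ is not higher. After an automorphism of $C$ is applied to $H$, the part $P$ contains all pendant edges of both graphs.

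If $F$ consists of $C$ and some pendant edges in $P$, every embedding of $F$ fixes $P$. Thus for $K\in\{G,H\}$,

$$\mathrm{inj}(F,K)=\kappa\sum_\gamma\prod_p\mathrm{inj}(F_p,K_{\gamma p}),\tag{3}$$

where $\gamma$ runs through the induced maps of positions of $P$ and $\kappa$ is a constant. Unless $P$ is a star, it has at least two marked branches in $G$. Moving a suitable leaf shows that if one graph has two marked branches, so does the other.

*Stars.* Suppose that $P$ is a star with at least two marked branches. Apply (1) to graphs $F$ with one marked branch, in order of decreasing weight. Each type of branch occurs equally often in $G$ and $H$, so $G\cong H$. If only one branch is marked, it is a tree. We walk down to the first vertex where it forks in $G$ or $H$ and argue in the same way. If it never forks, it is the same path in both graphs.

*Many marked branches.* Let their number $f$ be large. If $P$ is a dipole with branch sum $M$, use graphs $F$ with one or two marked branches. They determine $M$ if no automorphism of $C$ reverses $P$. Otherwise they determine $M+M^*$ and $M\otimes M+M^*\otimes M^*$, hence $M-M^*$ up to sign. In both cases $G\cong H$.

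If $P$ has a skeleton, choose four marked positions and a leaf in each. Form the combination from Lemma 2.1(b) using (3). The term of $\gamma$ vanishes if one of the four positions is not a mismatch. So some $\gamma$, with target $G$ or $H$, has mismatches at all four, while every other branch embeds in its image. Counting edges shows that $\gamma$ has at most eight mismatches. The $\binom f4$ choices thus give $\Omega(f^4)$ maps, contradicting Lemma 3.1.

*Few marked branches.* Now some branch $B$, say of $G$, has a weight $j\ge5$ such that no branch of either graph has weight $j-1$. Each leaf of $B$ must be moved within $B$, which turns $B$ into some $B'$. Applying (1) to the graph with only $B$ marked gives $B'\cong B$ or $B'\cong B^*$. Since $G\not\cong H$, the side $B$ has two poles and is asymmetric, and every leaf deletion in it is reversing.

Let $A$ be the lowest part containing all pendant edges of $B$. An isomorphism $B'\to B^*$ preserves $A$. If it fixed the poles of $A$, or if $A$ were symmetric, we could modify it inside $A$ to make $B$ symmetric. So $A$ is asymmetric, all its leaf deletions are reversing, and it has at least two marked branches.

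Suppose that $A$ is given by a skeleton. By (2) and (S2), exactly two branches are marked. Their weights sum to at least five, so for one of them no branch is one lighter. By (2), changing that branch alone gives $A^*$. This contradicts Lemma 3.2.

Suppose that $A$ is a dipole. A leaf deletion $R\to R^-$, followed by $S\to S^+$, gives $M-M^*=R-R^-+S-S^+$. If two terms cancel, then changing one branch gives $A^*$, contradicting Lemma 3.2. Otherwise $S^+\cong R^*$ and $S^*\cong R^-$. So $R$ is the heaviest type with a positive coefficient in $M-M^*$, and this coefficient is 1. This holds for every marked branch. They therefore all have type $R$, and the coefficient is their number, a contradiction. ∎

**Lemma 4.2.** *Threads in $G$ and $H$ have bounded length, and both graphs are planar.*

*Proof.* Delete the middle edge of a thread with more than $2W+3$ edges. This leaves two pendant paths with more than $W$ edges each, so the repair has an end in each. The old pendant edges stay pendant. The repair must therefore join the two tips, contrary to Lemma 2.1(a).

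A non-planar graph whose edge-deleted subgraphs are all planar is a subdivision of $K_5$ or $K_{3,3}$. For large $m$ it has a long thread. ∎

A *chain* is a sequence of vertices in which consecutive ones are joined by an edge or by two threads, and the inner vertices have no other edges.

**Lemma 4.3.** *Chains in $G$ and $H$ have bounded length.*

*Proof.* Let $\ell$ bound the length of threads. A *bead* is a cycle of length at most $2\ell$ with at most two vertices of degree above two. If there are two, we require that no third path of length at most $\ell$ joins them.

In a long chain choose $k$ beads with the same thread lengths $i\le j$, far from each other and from the ends. Here $k$ is large and even. For each, let $g\ge g'$ be the numbers of edges separating it from the neighbouring beads. Let $a$ be its end facing the gap $g$, and $b$ its other end. Delete the edge at $a$ of a thread of length $j$, so that the rest hangs at $b$. Take a repair giving $G$, as in Lemma 2.1(a).

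The deletion destroys $k$ beads and creates none. A new edge lies in at most one bead and creates no bead that avoids it. So each new edge lies in its own bead of length $i+j$ and destroys no other bead.

As $W$ is bounded, all but boundedly many hanging paths end in a new edge and have no other new edge nearby. The new bead then consists of the hanging path, the new edge, and a path of length $i$ from $b$. This path is not the old thread, since the new edge is not in $G$. So it runs into the gap $g'$, and the gaps become $g+i$ and $g'-i$.

The sum of the squared lengths of all threads thereby grows by $2i(g-g'+i)>0$. The remaining changes alter this sum by a bounded amount. For large $k$ this is a contradiction. ∎

## 5 The Descent

Let $K$ be a fragment. If it has two poles, join them by a root edge. The *frame* of $K$ is the node containing this edge. If $K$ has one pole $z$, a *frame* is any node containing $z$, or the edge at $z$ if that edge is a bridge.

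The *children* of a frame $N$ are the fragments formed by the components of $K-V(N)$. The branch at a position consists of the children with these poles, together with the edge itself if it is present. Since the interior of $K$ is connected, the poles of $K$ and the root edge carry nothing. In a cycle frame, every edge branch is a single edge or is solid.

We order frames by their *shape*. First comes $K_2$, then cycles by decreasing length, then 3-connected graphs by increasing number of edges. The *rank* refines this order. Among frames of equal shape, fewer children give a higher rank, and then a larger total number of poles of children does.

**Lemma 5.1.** *Add to $K$ an edge $e$ with an end in its interior. Then either $K+e$ has a frame of higher shape than $N$, or $N$ is still a frame and its rank does not decrease. If the rank stays the same, then $e$ is an edge of a child or joins adjacent vertices of $N$.*

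*Proof.* This is the usual effect of an insertion on the decomposition [5]. If $N=K_2$ and $e$ is incident with the pole, the pole now lies in a node. Otherwise, suppose first that the ends of $e$ lie in the branches of one edge of $N$ and its ends. Then $N$ remains a frame, and $e$ merges two children, gives a child a second pole, or is as stated.

In the remaining case, $e$ creates a path between two points of $N$ that are not on a common edge. A 3-connected frame then grows. A cycle is replaced by shorter cycles and possibly a 3-connected node, and one of these contains the root edge or the pole. ∎

A *descent* is a sequence $K_0,N_0,K_1,N_1,\dots$, continued until a frame has no children. Here $K_0$ is $G$ or $H$, with any vertex that is not a cut vertex as its pole. Each $N_i$ is a frame of $K_i$, and $K_{i+1}$ is a child of $N_i$. The *score* of the descent is

$$\bigl(\mathrm{rank}\,N_0,\ |K_1|,\ -|E(K_1)|,\ \mathrm{rank}\,N_1,\ |K_2|,\ -|E(K_2)|,\ \dots\bigr).$$

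Fix a descent with lexicographically largest score. By symmetry it lies in $G$. Note that $K_{i+1}$ is a largest child of $N_i$.

A set $X\subseteq E(K_i)$ is *admissible* if $K_i-X$ is still a fragment with the same poles. When $N_{i-1}$ is a cycle and $K_i$ has two poles, we also require that the branch containing $K_i$ remain solid.

**Lemma 5.2.** *Every repair of an admissible set $X\subseteq E(K_i)$ lies in $K_i$, and the repaired fragment has no frame of higher rank than $N_i$.*

*Proof.* We show by induction on $l\le i$ that the repair lies in $K_l$. If it does, the first $l$ steps of the descent have the same score in the repaired graph. By maximality, the repaired $K_l$ has no frame of higher rank than $N_l$.

For $l<i$, admissibility implies that $N_l$ is a frame of $K_l-X$ with unchanged rank. By Lemma 5.1, the repair preserves $N_l$ and the vertex sets and poles of its children. The child $K_{l+1}$ has lost $|X|$ edges. By maximality it must regain all of them. ∎

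## 6 Large Frames

**Proposition 6.1.** *For every $t$, if all children of $N_i$ have size less than $t$, then $|K_i|$ is bounded in terms of $t$.*

Throughout this section, write $K=K_i$ and $N=N_i$, and suppose that $K$ is large.

A position is *active* if its branch contains a cycle. For an edge of a cycle frame we require two independent cycles. A vertex of $N$ is *bare* if it is not a pole of $K$ and has no child attached to it alone.

**Bodies.** The isomorphism given by a repair need not fix $N$, so we first restrict where $N$ can go. The *body* of a node is obtained from the graph by replacing every component outside the node that has at least $t$ vertices by a mark recording its poles.

Suppose that $N$ is large and that a repair inside $K$ leaves a single node $N'$ of comparable size in $K$. Every other node with at least half as many vertices as $N$ has the interior of $K$ inside one of its discarded components. So the multiset of bodies of such nodes changes in only one element. Consequently:

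**(B)** The body of $N'$ is isomorphic to that of $N$ if the repair gives $G$, and to one fixed graph if it gives $H$.

### 6.1 Active Positions

**Lemma 6.2.** *The number $f$ of active positions is bounded.*

*Proof.* Suppose that $f$ is large. If at least $f/10$ active positions are vertices, let $F$ be the set of these. Otherwise, at most $f/10+O(1)$ vertices are not bare. By planarity, the active edges then have $\Omega(f)$ pairwise non-adjacent bare ends. Choose an active edge at each of these vertices and call the vertex its *private end*. Let $F$ be the set of chosen edges.

In the branch at each $p\in F$ choose an edge $e_p$ lying on a cycle. If $p=ab$ has private end $a$, choose $e_p$ so that $B_p-e_p-b$ is connected. If $N$ is a cycle, also keep $B_p$ solid. For the latter, extend two disjoint $a$–$b$ paths, without $b$, to a spanning tree of $B_p-b$, and choose $e_p$ outside the tree and the paths.

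Apply Lemma 2.1(b) to any four of these branches. The deleted set is admissible and preserves $N$. By Lemmas 5.1 and 5.2, the repair preserves $N$ too. By (B), we obtain an isomorphism $\gamma$ from $N$ to one of two fixed skeletons, with a bounded number of mismatches between the bodies.

Each chosen vertex position is a mismatch, since it gains no vertices and is not restored. For a chosen edge $p$ with private end $a$, either $a$ or an edge at $a$ is a mismatch. Indeed, the other edges at $a$ lose no vertices. If none of these positions is a mismatch, then whatever was left hanging at $a$ has returned to $p$, and $B_p$ is restored.

Hence each $\gamma$ arises from a bounded number of quadruples. There are $\Omega(f^4)$ quadruples, contradicting Lemma 3.1. ∎

**Lemma 6.3.** *Every branch in $K$ has bounded size.*

*Proof.* There are boundedly many types of children and boundedly many active positions. So we can choose bounded numbers $k_0\ll k_1$ such that each type occurs at each position at most $k_0$ times or at least $k_1$ times. Suppose that the second case occurs. Choose such a type $T$ with the fewest edges, occurring $r\ge k_1$ times at $p$. By Proposition 4.1, $T$ is a thread or contains a cycle.

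For every ordered choice of poles in the graph, list the number of fragments of type $T$ with these poles, omitting values that are at most $t$. A repair inside $K$ changes only entries belonging to $K$. There are boundedly many such entries in $G$. The same holds in $H$, which arises by repairing one admissible edge. So after any repair inside $K$, the entry at $p$, if it exceeds $t$, belongs to a fixed set of bounded size.

Delete one edge from each of $k\le k_1/4$ copies of $T$ at $p$, keeping their interiors connected and the deleted set admissible. Apply Lemma 2.1(b). No copy is restored. Apart from $O(1)$ exceptions, a new copy at $p$ must therefore use a child with fewer edges than $T$, situated at $p$ or at one of its ends. There are $O(k_0)$ such children.

The new entry at $p$ thus lies between $r-3k$ and $r-k+O(k_0)$. As $k_1\gg k_0$, we can choose $k$ so that this interval misses the fixed set, a contradiction. ∎

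It follows that $N$ is large. It is not a cycle, by Proposition 4.1 and Lemma 4.3. So $N$ is 3-connected, and all but boundedly many of its edges carry threads and of its vertices are bare.

### 6.2 Large 3-connected Frames

*Proof of Proposition 6.1.* It remains to exclude the situation just described. Put $\nu=|V(N)|$.

*Step 1: many removable pairs.* The vertices and faces of $N$ are its *cells*, and their degrees and lengths are their *sizes*. Fix a small $\varepsilon>0$. By pigeonhole there is a bounded $D\ge\varepsilon^{-2}$ such that at most $\varepsilon\nu$ edges are incident with a cell of size in $(\sqrt D,D]$. A cell is *big* if its size exceeds $D$, and *small* otherwise. Vertices inside branches count as small.

An edge of $N$ is *good* if:

- its branch is a thread and its small ends are bare;
- at most one of its two ends and two faces is big;
- none of these four cells is a small cell incident with two big ones.

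There are $O(\nu/D)$ big cells. By planarity and 3-connectivity, $O(\nu/D)$ edges violate the second condition, and $O(\nu/D)$ small cells are incident with two big ones. Hence all but $O(\varepsilon\nu)$ edges are good. A good edge with a big end is a *spoke*.

The *neighbourhood* of a good edge consists of the vertices along the small faces at its small ends. It has bounded size. Fix $\delta\ll\varepsilon/D^3$ and call a vertex *huge* if its degree exceeds $\delta\nu$. Two good edges are *apart* if no end of one lies in the neighbourhood of the other, huge vertices excepted.

Choose three good edges in turn, pairwise apart, each removable after the previous ones are deleted. By Theorem 2.3 there are $\Omega(\nu^3)$ choices. If one of the three is put back, its ends do not lie on a common thread, since it was removable and the others are apart from it. So the graph remains a subdivision of a 3-connected graph [1].

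Two of the three edges are both spokes or both not spokes. We obtain $\Omega(\nu^2)$ jointly removable pairs of good edges that are apart, and we may assume that all these edges are of the same kind.

*Step 2: comparing repairs.* For each pair, delete an end edge from both threads, so that the rest of each thread hangs at a small end. This set $X$ is admissible. Lemma 2.1(a) gives a repair $X'$ which is disjoint from $E(G)$ and yields $G$.

Fix a bounded threshold exceeding the size of every branch that such a repair can create. Let $B$ arise from $G$ by shrinking each branch of $N$ above this threshold to a marked edge or vertex. Only branches outside $K$ are affected. The proof of (B), with whole branches discarded, gives an isomorphism
$$\varphi:B-X+X'\to B.$$

Let $\hat B$ be the block of $B$ containing $N$. The corresponding block after the repair is isomorphic to $\hat B$. It therefore arises by removing the two threads and adding two *ears*, that is, paths attached by their ends. If the threads are not spokes, no ear ends at a big vertex, since the degree sequence of the block is preserved.

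Fix an embedding of the target and pull it back by $\varphi$. By joint removability, its restriction to the old edges comes from one of boundedly many embeddings of $\hat B$. There are $O(\nu)$ possible images of a fixed dart (an edge with a direction). So we can find an arbitrarily large family of pairs that give the same embedding and the same image of this dart.

For each member, form the set consisting of the neighbourhoods of its threads, the ends of its ears, and the huge vertices. By the sunflower lemma [7], pass to a subfamily in which any two of these sets meet in the same *kernel*. By pigeonhole, we may also assume the following.

1. A deleted thread whose neighbourhood contains a small kernel vertex is *common* to all members.
2. All members have equally many ear ends in each corner at a small kernel vertex. The same holds at a big kernel vertex for each corner whose face contains another big kernel vertex.

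Take two members, with repaired graphs $B_1,B_2$, and put $\psi=\varphi_2^{-1}\varphi_1$. This isomorphism preserves the embeddings of the blocks and fixes a dart. At least one deleted thread is not common.

We claim that $\psi$ does not fix both ends of a non-common thread $f$. Say $f$ was damaged in $B_1$. It is intact in $B_2$, so $B_1$ would have a thread of the same length with the same ends. If $f$ is a single edge, this contradicts the choice of $X'$. Otherwise, the small end $a$ at which the rest of $f$ hangs has its original degree in both graphs, so it has no new edge. The new thread cannot start along another old edge at $a$, because $f$ is removable. It therefore follows the rest of $f$ and ends with the deleted edge, which is impossible.

*Step 3: the frontier.* Remove from $\hat B$ the threads of both members, obtaining $B_0$. This graph is connected, since each removed thread has a small face containing no other removed thread. The map $\psi$ fixes some edges of $B_0$ pointwise, but by the claim not all of them.

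Call a corner of $B_0$ a *frontier corner* if it lies between a fixed edge and a non-fixed one, and call its vertex a *frontier vertex*. The blocks of $B_1$ and $B_2$ must have different numbers of additional darts in such a corner. Frontier vertices are fixed by $\psi$. Every vertex and every face has an even number of frontier corners.

Some frontier vertex lies outside the kernel. Indeed, small kernel vertices are excluded by condition 2. If the threads are not spokes, big vertices have no additional darts. If they are spokes, all faces of $B_0$ are bounded by cycles. A face whose frontier corners were all at big kernel vertices would contain two of them, again contradicting condition 2.

Let $v$ be any frontier vertex outside the kernel. Only one member alters it, and its degree is the same in both blocks. So $v$ is an end of a non-common thread $f$ and of exactly one ear. These two darts lie in its two frontier corners.

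At least one of these corners lies in a small face, or in the union of the two small faces at $f$. For a spoke, take the corner containing $f$. Otherwise, use that $v$ lies on at most one big face. The chosen face has another frontier corner, at a vertex $u\ne v$ in the neighbourhood of $f$.

By the claim, $u$ is not the other end of $f$. It is not big: a spoke has no other big vertex on its faces, and in the other case big vertices are not frontier vertices. So $u$ is small, and by condition 1 it is outside the kernel. The previous argument now makes $u$ an end of the other thread of the same member. But the two threads are apart, a contradiction. ∎

## 7 Reversals and the Proof of the Main Theorem

By Proposition 6.1, $|K_i|$ is bounded in terms of $|K_{i+1}|$, and the last fragment has bounded size. So the length of the descent tends to infinity with $m$.

The interior of $K_i$ is connected, and at most two of its vertices outside the interior of $K_{i+3}$ have neighbours in that interior. Hence the difference of the two interiors contains an edge. It follows that $G$, and by (1) also $H$, has an arbitrarily large matching. Lemma 2.2 thus applies to all fragments of bounded size.

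Fix a large constant $c$. By Proposition 4.1 and Lemma 4.2, every $K_i$ with $|K_i|\ge c$ has an admissible edge.

### 7.1 Fragments of Bounded Size

**Lemma 7.1.** *If $|K_i|$ is bounded and at least $c$, then $K_i$ has two poles and is asymmetric. For every admissible edge $e$ there is $e'\neq e$ with $K_i-e+e'\cong K_i^*$.*

*Proof.* By Lemmas 2.1(a) and 5.2, $H$ arises by replacing $K_i$ with some $K'=K_i-e+e'$. Suppose that $K_i$ has one pole. Other fragments with one pole and the same size are disjoint from its interior. Lemma 2.2 then gives $K'\cong K_i$, so $G\cong H$.

Thus $K_i$ has two poles. So do any bounded number of its predecessors, since their sizes are bounded too. The block containing the poles of $K_i$ therefore has many more than $|K_i|$ vertices outside $K_i$.

The poles of $K_i$ are joined by three disjoint paths, before and after the repair. Another fragment of the same size that meets its interior would have a pole in that interior and would contain a pole of $K_i$. It would then contain all but one of those outside vertices of the block, which is impossible.

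Lemma 2.2 now gives $K'\cong K_i$ or $K'\cong K_i^*$. The first case would imply $G\cong H$. ∎

By Proposition 4.1, we can choose a long interval of indices to which Lemma 7.1 applies and on which $K_i$ and $K_{i+1}$ have the same pendant edges. All indices below lie in this interval. Let $B_i$ be the branch of $N_i$ containing $K_{i+1}$, at position $p$.

**Lemma 7.2.** *The branch $B_i$ is asymmetric, and a symmetry of $N_i$ reverses the root edge and $p$ and has no other mismatch. All other edge branches are paths, and all vertex branches are trivial. If $N_i$ and $N_{i+1}$ are both cycles, then $B_i$ consists of $K_{i+1}$ and one path.*

*Proof.* Apply Lemma 7.1 to both $K_i$ and $K_{i+1}$, with an admissible edge of $K_{i+1}$. It shows that changing $B_i$ alone turns $K_i$ into $K_i^*$. So Lemma 3.2 gives the first statement. We now use its second statement, with cyclomatic numbers as weights.

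A child with one pole contains a cycle, as it has no pendant edges. Delete an edge so that it remains a fragment. The rank is unchanged, so by Lemma 5.1 the repair changes a single branch. These reductions are reversing, and hence there is no such child.

Next, delete a cycle edge from an edge branch other than $B_i$. Leave nothing hanging at a pole of $K_i$, and keep the branch solid if $N_i$ is a cycle. The repair preserves the frame and must reattach whatever hangs at its vertices. So it changes a single edge branch, and these reductions are reversing too. Hence there are none. This proves the second statement, except that a cycle frame may still have branches consisting of two threads.

In that case, Lemma 4.3 and the choice of $c$ show that $B_i$ contains most edges of $K_i$. Delete an admissible edge from one of those threads. After the repair, the solid side $B_i$ lies in one branch, which must be the one mapped onto $B_i$. Counting edges shows that this branch is $B_i$ itself. The isomorphism reverses it, a contradiction.

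Finally, let both frames be cycles. Then $B_i$ is a dipole with $K_{i+1}$ and at least one other branch. Delete an edge from another branch, keeping that branch a fragment if it contains a cycle and keeping $B_i$ solid. The repair preserves $N_i$, and the only symmetry of $N_i$ has a mismatch at $p$. So the repair turns $B_i$ into $B_i^*$. It merges no two branches, since their number is preserved. By Lemma 3.2 no such deletion exists, so the only other branch is one path. ∎

### 7.2 The Graph Between Two Fragments

*Proof of Theorem 1.1.* We choose a fragment $K$ and a solid asymmetric side $B$ inside it. One of the following cases occurs.

- *Some $N_i$ is 3-connected.* Let $K=K_{i-1}$ if $N_{i-1}$ is a cycle and $B_{i-1}=K_i$. Otherwise let $K=K_i$. Let $B=B_i$ if this side is solid, and $B=B_{i+1}$ otherwise.
- *Both $N_i$ and $N_{i+1}$ are cycles.* Let $K=K_i$ and $B=B_{i+1}$.

In both cases, every edge whose deletion leaves $K$ a fragment is admissible.

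Let $Q$ arise from $K$ by adding the root edge $\pi=ab$ and replacing $B$ by an edge $\pi'=a'b'$. By Lemma 7.2, $Q$ has an automorphism $\tau$ reversing $\pi$ and $\pi'$. In the first case, $Q$ is a subdivision of $N_i$. In the second, it is a cycle with one chordal path separating $\pi$ from $\pi'$.

We choose a thread $f$ of $Q$ as follows.

1. If $N_i$ is 3-connected and not $K_4$, take a removable thread containing neither $\pi$ nor $\pi'$. It exists by Theorem 2.3.
2. If $N_i=K_4$, the four threads avoiding $\pi$ and $\pi'$ form two $\tau$-orbits. Their lengths differ, since otherwise $K$ would be symmetric. Take a longer thread.
3. In the second case, take the chordal path.

Delete an end edge $e$ of $f$, leaving nothing hanging at $a$ or $b$. Lemma 7.1 gives $e'\ne e$ and an isomorphism $\varphi:K-e+e'\to K$ exchanging $a$ and $b$.

*The side $B$ is preserved.* Work in the block of $K+\pi$ containing $\pi$, and let $\hat B$ be its intersection with $B$. Consider only sides avoiding $\pi$. The repair replaces $f$ by an ear $f'$ of the same length. Every solid side of the original block either lies in $\hat B$ or has more than $|E(\hat B)|+|E(f)|$ edges.

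Suppose that $f'$ has an end in the interior of $\hat B$. Its other end is outside $\hat B$, since otherwise $\hat B+f'$ would be a solid side of an excluded size. Put $B'=\varphi^{-1}(\hat B)$. As $\hat B$ is solid and is an entire branch, the side $B'-f'$ is nested with it or edge-disjoint from it.

If $B'$ contains $\hat B$, it also contains $f'$ and has too many edges. If $B'-f'$ lies in $\hat B$, then $B'$ avoids $f'$ and has too few edges. If $B'-f'$ is edge-disjoint from $\hat B$, then $B'$ is a side of $Q-f$ avoiding $\pi$ and $\pi'$. Such a side is a path. All three possibilities are contradictory.

So $f'$ avoids the interior of $\hat B$, and $\varphi$ maps $B$ onto itself. Since $B$ is asymmetric, we obtain an isomorphism

$$\varphi:Q'=Q-e+e'\to Q\quad\text{exchanging }a,b\text{ and fixing }a',b'.\tag{4}$$

*Choices 2 and 3.* Measure distances without using $\pi$ or $\pi'$. We can name the ends of $\pi'$ so that $d_Q(a,a')<d_Q(b,a')$ and a shortest $a$–$a'$ path avoids $f$. This path survives in $Q'$. But (4) gives $d_{Q'}(a,a')=d_Q(b,a')$, a contradiction.

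*Choice 1.* Since $Q-f$ has a unique embedding, we embed $Q$ and $Q'$ compatibly. The automorphism $\tau'=\varphi^{-1}\tau\varphi$ of $Q'$ reverses $\pi$ and $\pi'$. It is a half-turn or a reflection, according as $\tau$ is.

Call a pair $\{v,\tau v\}$ *touched* if it contains an end of $f$ or $f'$. Call it *balanced* if passing from $Q$ to $Q'$ changes the degrees of $v$ and $\tau v$ by the same amount. If $\tau$ and $\tau'$ agree on a dart into $v$, then the pair of $v$ is balanced. If this pair is also untouched, they agree on all darts at $v$. Agreement therefore propagates from $\pi$ and from $\pi'$ until it meets a touched pair.

The threads $f$ and $f'$ have at most one common end. If they have one, only its pair can be a balanced touched pair of distinct vertices. If they have none, both are single edges, and the only such pairs are the ends of $f$ and the ends of $f'$.

Suppose that $\tau$ is a half-turn. It fixes no vertex and does not preserve $f$. So there is at most one balanced touched pair, and some end $y$ of $f$ is outside it. The pair misses the thread containing $\pi$ or the one containing $\pi'$. By 3-connectivity, there is a path from that edge to $y$ avoiding the pair. The first touched pair met by this path is unbalanced, a contradiction.

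Suppose that $\tau$ is a reflection. Name the ends of $\pi'$ so that $a$ and $a'$ are on the same side of its mirror. By (4), they are on opposite sides of the mirror of $\tau'$. By (S3), there is an $a$–$a'$ path $L$ strictly on one side of the mirror of $\tau$.

If $L$ meets two balanced touched pairs, then $\tau$ reverses both $f$ and $f'$. It is then an automorphism of $Q'$, so $\tau'=\tau$, which is impossible. Otherwise, propagate agreement along $L$ from both ends. We either meet an unbalanced pair, which is a contradiction, or find that $L$ lies in $Q'$ and $\tau'=\tau$ on all of it.

In the latter case, $\tau'$ fixes no vertex of $L$ and reverses none of its edges. So $L$ does not meet the mirror of $\tau'$, although its ends lie on opposite sides. This contradiction proves the theorem. ∎

## 8 Concluding Remarks

The proof establishes three facts about a hypothetical large planar counterexample.

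- Its pendant trees, threads and chains have bounded size (Section 4).
- Along an extremal descent, repairs stay in place and sizes decrease gradually (Lemma 5.2 and Proposition 6.1).
- The two graphs differ by the reversal of a bounded fragment (Lemma 7.1), which the symmetries of polyhedra exclude.

**Small graphs.** The constant $m_0$ comes from repeated pigeonhole and sunflower arguments and is far beyond a computer search. Removing it would need exact versions of Sections 4 and 6.

**Vertex reconstruction.** Our argument depends on Lemma 2.1 and on the fact that deleting an edge preserves vertex counts. It does not prove that planar graphs are determined by their vertex decks.

**Other surfaces.** Lemmas 2.1, 2.2 and 5.2 do not use planarity. Do all sufficiently large graphs on a fixed surface satisfy the conjecture? A proof along these lines would need a replacement for Section 7.2 when the graph between two fragments is not planar.

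## References

1. D. Barnette and B. Grünbaum. On Steinitz's theorem concerning convex 3-polytopes and on some properties of planar graphs. In *The Many Facets of Graph Theory*, Springer, 1969.
2. M. Bilinski, Y. S. Kwon and X. Yu. On the reconstruction of planar graphs. *J. Combin. Theory Ser. B* 97 (2007).
3. J. A. Bondy. On Ulam's conjecture for separable graphs. *Pacific J. Math.* 31 (1969).
4. J. A. Bondy. A graph reconstructor's manual. In *Surveys in Combinatorics*, LMS Lecture Note Series 166, 1991.
5. G. Di Battista and R. Tamassia. On-line maintenance of triconnected components with SPQR-trees. *Algorithmica* 15 (1996).
6. E. Dufresne, G. Jeronimo, J. Kenkel, H. Lindo and N. Villamizar. Shuffling the deck: invariant theory and the graph reconstruction conjecture. arXiv:2604.16567.
7. P. Erdős and R. Rado. Intersection theorems for systems of sets. *J. London Math. Soc.* 35 (1960).
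8. H. Fan et al. The edge-reconstruction of planar graphs with minimum degree at least three, I–IV. See the bibliography of [15].
9. H. Fan, Y.-L. Wu and C. K. Wong. On fixed edges and edge-reconstruction of series-parallel networks. *Graphs Combin.* 17 (2001).
10. J. Fiala, P. Klavík, J. Kratochvíl and R. Nedela. 3-connected reduction for regular graph covers. arXiv:1503.06556.
11. S. Fiorini and J. Lauri. Edge-reconstruction of 4-connected planar graphs. *J. Graph Theory* 6 (1982).
12. W. B. Giles. The reconstruction of outerplanar graphs. *J. Combin. Theory Ser. B* 16 (1974).
13. F. Harary. On the reconstruction of a graph from a collection of subgraphs. In *Theory of Graphs and its Applications*, Prague, 1964.
14. D. A. Holton, B. Jackson, A. Saito and N. C. Wormald. Removable edges in 3-connected graphs. *J. Graph Theory* 14 (1990).
15. S. Ivanov. The class edge-reconstruction number of a maximal planar graph is one or two. arXiv:2609.02389.
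16. J. Lauri. Edge-reconstruction of planar graphs with minimum valency 5. *J. Graph Theory* 3 (1979).
17. L. Lovász. A note on the line reconstruction problem. *J. Combin. Theory Ser. B* 13 (1972).
18. P. Mani. Automorphismen von polyedrischen Graphen. *Math. Ann.* 192 (1971).
19. V. Müller. The edge reconstruction hypothesis is true for graphs with more than $n\log_2 n$ edges. *J. Combin. Theory Ser. B* 22 (1977).
20. C. St. J. A. Nash-Williams. The reconstruction problem. In *Selected Topics in Graph Theory*, Academic Press, 1978.
21. W. T. Tutte. *Connectivity in Graphs*. University of Toronto Press, 1966.
22. H. Whitney. Congruent graphs and the connectivity of graphs. *Amer. J. Math.* 54 (1932).
23. Y. Zhao. On the edge reconstruction of graphs embedded in surfaces, I–III. See the bibliography of [15].
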